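\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\HH}{\operatorname{H}}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The Godbillon-Vey Class and Entropy]
{The Godbillon-Vey Class and Entropy in Arbitrary Codimension}
\author{Claude}
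\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth foliation of a closed manifold, of any codimension, has
positive geometric entropy if its Godbillon-Vey class is nonzero. The same holds
for every residual secondary class. We bound these classes, and hence the higher
indices that they define, by integrals of a local entropy.
\end{abstract}
\maketitle

\section{Introduction}

A free proper cocompact action of a smooth Hausdorff \'etale groupoid $G$ on a
manifold $P$ gives a foliation $\F$ of the closed manifold $M = P/G$. Connes'
index theorem \cite[Section III.7]{Connes}, in the form proved by Gorokhovsky
and Lott \cite[Theorem 6]{GL}, says that
\begin{equation} \label{index}
\langle \ch(\Ind(D)), \eta \rangle \: = \:
\int_M \widehat{A}(T\F) \: \ch(V) \: \nu^* \Phi_\eta.
\end{equation}
Here $D$ is a $G$-invariant family of Dirac operators twisted by $V$, and $\eta$
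is a closed graded trace, with associated class $\nu^* \Phi_\eta$ on $M$. The
basic example which goes beyond invariant transverse currents is the one in
which $\nu^* \Phi_\eta$ is the Godbillon-Vey class; see \cite{AAS} for a recent
treatment in KK-theory. The formula does not tell us for which foliations this
index can be nonzero. In this paper we show, in every codimension, that such
foliations have positive entropy.

The statement is easiest to see for a cross-product groupoid. Suppose that a
finitely-generated group $\Gamma$ acts smoothly on a closed oriented
$q$-dimensional manifold $B$, preserving the orientation. Consider subsets of $B$
in which any two points can be moved $\epsilon$ apart by some element of word
length at most $n$. The entropy of the action is the exponential growth rate in
$n$ of the largest cardinality of such a subset, in the limit $\epsilon \to 0$
\cite{GLW}. The Jacobians of the action define the Bott-Thurston class in
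$\HH^{q+1}(\Gamma; \R)$ \cite{Bott2}. We show that this class vanishes when the
entropy does.

We now give the general statement. Let $\F$ be a $C^\infty$ foliation of
codimension $q$ on a closed manifold $M$. Choose a Bott connection and a Euclidean
metric on $TM/T\F$. They give Chern-Weil forms $c_1, \ldots, c_q$ and, for odd
$k \le q$, transgression forms $h_k$ of degree $2k-1$ with $dh_k = c_k$
\cite{Bott1}. Let $\I$ be the ideal of forms whose restriction to each leaf is
zero. Then $c_k \in \I^k$ and $\I^{q+1} = 0$. Hence the form
\begin{equation} \label{residual}
h_{k_1} \cdots h_{k_s} \: c_1^{j_1} \cdots c_q^{j_q}, \qquad
s \ge 1, \quad j_1 + 2 j_2 + \ldots + q j_q = q,
\end{equation}
is closed. Its cohomology class does not depend on the choices. These classes are
the {\em residual secondary classes} of $\F$. The Godbillon-Vey class is a
nonzero multiple of $[h_1 c_1^q]$.

\begin{theorem} \label{T1}
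If the geometric entropy of $\F$ is zero then all residual secondary classes of
$\F$ vanish. In particular, a foliation with nonzero Godbillon-Vey class has
positive geometric entropy.
\end{theorem}

We deduce this from an inequality. In Section \ref{S2} we fix a compact
transversal $T_0$ and define a local entropy function
$\ent : T_0 \to [0, \infty)$. Almost everywhere, it is bounded above by the
entropy of the holonomy pseudogroup. If $M$ is not orientable then the form
$\psi$ below takes values in the orientation bundle.

\begin{theorem} \label{T2}
There is a constant $C$ such that for each odd $k \le q$ and each closed form
$\psi \in \I^q$ of degree $\dim(M) - 2k + 1$,
\begin{equation}
\left| \int_M h_k \wedge \psi \right| \: \le \: C \: \| \psi \|_\infty \cdot
\begin{cases}
\int_{T_0} \ent(x) \: dx & \text{if } k = 1, \\[4pt]
\int_{T_0} \sqrt{\ent(x)} \: dx & \text{if } k \ge 3.
\end{cases}
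\end{equation}
Consequently, if some residual secondary class is nonzero then the local entropy
is positive on a set of positive Lebesgue measure.
\end{theorem}

In codimension one, Theorem \ref{T1} is known. Duminy \cite{Duminy} proved that a
nonzero Godbillon-Vey class forces a resilient leaf; see also \cite{CaCo} and
\cite{HL}. Ghys, Langevin and Walczak \cite{GLW}, who introduced geometric
entropy, showed that in codimension one its positivity is equivalent to the
existence of such a leaf. These arguments depend on the one-dimensionality of the
transversal.

In higher codimension, the closest earlier work is that of Heitsch and Hurder
\cite{HH}, Hurder \cite{Hurder1} and Hurder and Katok \cite{HK}. Heitsch and
Hurder showed that the residual classes can be localized to measurable saturated
sets, and estimated using measurable transverse data. Hurder showed that a nonzero
Godbillon-Vey class forces exponential growth of a positive-measure set of leaves.
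Hurder and Katok showed that the residual classes which involve some $h_k$ with
$k \ge 3$ vanish for amenable foliations. Neither exponential growth nor
nonamenability implies positive entropy, as one sees from a free group of
rotations of $S^2$. The problem of relating secondary classes to entropy in higher
codimension is discussed in the surveys \cite{Hurder2} and \cite{Hurder3}. To our
knowledge, Theorem \ref{T1} is new for every $q \ge 2$, even for the Godbillon-Vey
class.

The two cases of Theorem \ref{T2} have different proofs. For $k = 1$, following
\cite{HH}, we need a measurable transverse volume which is almost
holonomy-invariant. We obtain one by summing the reciprocals of the volumes of
Bowen balls. For $k \ge 3$ we use a random walk on the transversal which is
reversible with respect to Lebesgue measure. Such a walk exists whether or not
there is an invariant transverse measure. We prove that its Lyapunov exponent is
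bounded by the local entropy. This gives an almost invariant family of probability
measures on the flags of the normal bundle. Each flag determines a leafwise
primitive of $h_k$, and we average these primitives.

We do not prove that {\em all} secondary classes vanish when the entropy is zero.
For $q \le 2$ every secondary class is a combination of residual ones, so there is
nothing left over. For $q \ge 3$ there are other classes, the first being
$[h_3 c_2]$, and our method does not reach them.

The paper is organized as follows. Section \ref{S2} defines the local entropy and
the random walk. Section \ref{S3} constructs the almost invariant volume. Section
\ref{S4} bounds the Lyapunov exponent, and Section \ref{S5} constructs the measures
on flags. In Section \ref{S6} we prove Theorems \ref{T1} and \ref{T2} and give
consequences for group actions and for the index (\ref{index}). A reader who is
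only interested in the Godbillon-Vey class can skip Sections \ref{S4} and
\ref{S5}. Sources for the individual techniques are given at the beginnings of the
sections.

\section{Local Entropy} \label{S2}

In this section we fix generators for the holonomy pseudogroup and define a
reversible random walk. We then define the local entropy, on the model of Brin and
Katok \cite{BK}, and compare it with the entropy.

Choose a finite regular foliated atlas $\{U_i\}$ \cite[Section 1.2]{CC}. Thus
$U_i$ is the product of an open ball with an open ball $T_i \subset \R^q$, and the
plaques are the fibers of the projection $\pi_i : U_i \to T_i$. If $U_i$ meets
$U_j$ then there is a diffeomorphism
$g_{ji} : \pi_i(U_i \cap U_j) \to \pi_j(U_i \cap U_j)$ with
$\pi_j = g_{ji} \circ \pi_i$ on $U_i \cap U_j$. We place the $T_i$ in a single
copy of $\R^q$, at mutual distance at least one, and put $T = \bigcup_i T_i$. The
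Lebesgue measure of $Y \subset \R^q$ is denoted by $|Y|$.

Let $S$ be the set of letters $g_{ji}$, $i \neq j$, together with the identity map
$e$ of $T$. Given a word $w = (g_1, \ldots, g_n)$ and a point $x$, we write
$x_0 = x$ and $x_k = g_k(x_{k-1})$, when these are defined. We put $w(x) = x_n$
and let $A_w(x) \in \GL_q(\R)$ be the derivative of $w$ at $x$. We put
$J_w = |\det A_w|$.

Two points $x, y \in T$ are {\em $(n, \epsilon)$-separated} if some word $w$ of
length at most $n$ is defined at both and satisfies $|w(x) - w(y)| \ge \epsilon$.
Let $N(n, \epsilon) < \infty$ be the largest cardinality of a set of pairwise
$(n, \epsilon)$-separated points, and put
\begin{equation}
\Ent \: = \: \lim_{\epsilon \to 0} \: \limsup_{n \to \infty} \:
\frac{1}{n} \log N(n, \epsilon).
\end{equation}
The geometric entropy of $\F$ is zero if and only if $\Ent = 0$; see \cite{GLW}
and \cite[Chapter 13]{CC}. This is all that we use about geometric entropy.

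Let $\{\phi_i\}$ be a smooth partition of unity with $\supp(\phi_i)$ compact in
$U_i$. For $g = g_{ji}$, put
$L_g = \pi_i(\supp(\phi_i) \cap \supp(\phi_j))$. For each $g \neq e$, choose a
smooth function $p_g \ge 0$ on $\R^q$, with compact support $K_g$ in the domain of
$g$, so that $p_g > 0$ on $L_g$ and
\begin{equation} \label{balance}
p_g(x) \: = \: p_{g^{-1}}(gx) \: J_g(x).
\end{equation}
To do so, choose $p_{g_{ji}}$ for $i < j$ and use (\ref{balance}) to define the
others. Note that $g K_g = K_{g^{-1}}$. After multiplying by a constant, we can
assume that $p_e = 1 - \sum_{g \neq e} p_g$ is at least $\frac12$. Let
$T_0 \subset T$ be a compact set which contains all of the sets $K_g$ and
$\pi_i(\supp(\phi_i))$. Put $K_e = T_0$.

For $x \in T_0$, the numbers
\begin{equation}
P_x(w) \: = \: \prod_{k=1}^n p_{g_k}(x_{k-1})
\end{equation}
form a probability distribution on the words of length $n$. Here $P_x(w) = 0$ if
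$w$ is not defined at $x$. The resulting walk stays in $T_0$. We call a Borel set
$Y \subset T_0$ {\em invariant} if $g(Y \cap K_g) \subset Y$ for all $g \in S$. From
(\ref{balance}) we have $P_x(w) = P_{w(x)}(w^{-1}) J_w(x)$. Hence if $Y$ is
invariant and $f$ is bounded and Borel then
\begin{equation} \label{reversible}
\int_Y \sum_w P_x(w) \: f(w(x), w^{-1}) \: dx \: = \:
\int_Y \sum_w P_x(w) \: f(x, w) \: dx,
\end{equation}
where the sums are over the words of a given length. In particular, Lebesgue
measure on $Y$ is stationary for the walk.

Let $K_g^s$ be the closed $s$-neighborhood of $K_g$ in $\R^q$. Fix $r > 0$ so that
$K_g^{2r}$ lies in the domain of $g$, for all $g \in S$. A word is {\em admissible
at $x$} if $x_{k-1} \in K_{g_k}^r$ for each $k$. From now on,
$0 < \epsilon \le r/2$.

\begin{definition}
For $x \in T_0$, the Bowen ball $\B_n(x, \epsilon)$ is the set of $y \in T$ such
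that every word $w$ of length at most $n$ which is admissible at $x$ is defined at
$y$, with $|w(x) - w(y)| < \epsilon$. The local entropy at $x$ is
\begin{equation} \label{localent}
\ent(x) \: = \: \lim_{\epsilon \to 0} \: \limsup_{n \to \infty} \:
- \frac{1}{n} \log |\B_n(x, \epsilon)|.
\end{equation}
\end{definition}

The empty word is allowed, so $\B_n(x, \epsilon)$ lies in the Euclidean
$\epsilon$-ball around $x$. If $\kappa \ge 1$ bounds $\|A_g\|$ on $K_g^{2r}$, for
all $g$, then $\B_n(x, \epsilon)$ contains the ball of radius
$\epsilon \kappa^{-n}$. Thus $\ent$ is a bounded nonnegative Borel function. The
$\limsup$ in (\ref{localent}) increases as $\epsilon$ decreases, so it is at most
$\ent(x)$ for every $\epsilon$.

\begin{lemma} \label{L1}
1. If $x \in K_g$ then $g(\B_{n+1}(x, \epsilon)) \subset \B_n(gx, \epsilon)$.\\
2. We have $\int_{T_0} |\B_n(x, \epsilon)|^{-1} \: dx \le N(n, \epsilon/2)$.\\
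3. Given $a > 0$, put
$G_n = \{ x \in T_0 : |\B_n(x, \epsilon)| \ge e^{-an} \}$. There is a set
$Z \subset G_n$, of cardinality at most $|T| \, e^{an}$, with the following
property. For each $x \in G_n$ there is a $z \in Z$ such that every word of length
$n$ with $P_x(w) > 0$ is admissible at $z$, and satisfies
$|x_k - z_k| < 2\epsilon$ for $0 \le k \le n$.
\end{lemma}
\begin{proof}
If $w$ is admissible at $gx$ then the word consisting of $g$ followed by $w$ is
admissible at $x$. This gives part 1.

For part 2, take a maximal $(n, \epsilon/2)$-separated subset of $T_0$. Partition
$T_0$ into Borel sets $E_z$, indexed by the points $z$ of this subset, so that no
point of $E_z$ is $(n, \epsilon/2)$-separated from $z$. Take $x, y \in E_z$ and a
word of length at most $n$ which is admissible at $x$. Suppose that its first $k$
letters can be applied to $y$ and $z$. Then $|x_k - z_k|$ and $|y_k - z_k|$ are less
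than $\epsilon/2$. If there is a further letter $g_{k+1}$ then $y_k$ and $z_k$ lie in
$K_{g_{k+1}}^{2r}$, so it too can be applied. By induction,
$y \in \B_n(x, \epsilon)$. Thus $E_z \subset \B_n(x, \epsilon)$ for all
$x \in E_z$, and $E_z$ contributes at most one to the integral.

For part 3, let $Z \subset G_n$ be maximal with the property that the sets
$\B_n(z, \epsilon)$, $z \in Z$, are disjoint. Its cardinality is at most
$|T| \, e^{an}$. Given $x \in G_n$, there are $z \in Z$ and
$y \in \B_n(x, \epsilon) \cap \B_n(z, \epsilon)$. Suppose that $P_x(w) > 0$ and
that the first $k$ letters of $w$ form a word which is admissible at $z$. Comparing
both $x_k$ and $z_k$ with $y_k$ gives $|x_k - z_k| < 2\epsilon \le r$. If $k < n$
then $x_k \in K_{g_{k+1}}$, so $z_k \in K_{g_{k+1}}^r$. The claim follows by
induction.
\end{proof}

\begin{proposition} \label{P1}
If $x \in K_g$ then $\ent(gx) = \ent(x)$. For almost all $x \in T_0$, we have
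$\ent(x) \le \Ent$.
\end{proposition}
\begin{proof}
As $J_g$ is bounded below on $K_g^{2r}$, Lemma \ref{L1}.1 gives
$\ent(gx) \le \ent(x)$. The opposite inequality comes from $g^{-1}$. If $a > \Ent$
then by Lemma \ref{L1}.2,
\begin{equation}
\sum_n |T_0 - G_n| \: \le \: \sum_n e^{-an} N(n, \epsilon/2) \: < \: \infty.
\end{equation}
So almost every $x$ lies in $G_n$ for all large $n$. Now let $\epsilon \to 0$ and
$a \to \Ent$ along sequences.
\end{proof}

\section{Almost Invariant Volumes} \label{S3}

In this section we turn a bound on the local entropy into a measurable transverse
volume with small distortion. The series that we use is in the spirit of
Patterson's construction of conformal densities \cite{Patterson}.

\begin{proposition} \label{P2}
Let $Y$ be an invariant set on which $\ent < a$. For each $\delta > 0$ there is a
Borel function $u : Y \to (0, \infty)$, bounded away from zero, such that for all
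$g \in S$ and $x \in Y \cap K_g$,
\begin{equation} \label{tempered}
\left| \log J_g(x) + \log u(gx) - \log u(x) \right| \: \le \: a + \delta.
\end{equation}
\end{proposition}
\begin{proof}
Choose $\epsilon$ so that $J_g(y) \ge e^{-\delta} J_g(x)$ whenever $x \in K_g$ and
$|x - y| < \epsilon$. Put
\begin{equation}
u(x) \: = \: \sum_{n=0}^\infty \frac{e^{-an}}{|\B_n(x, \epsilon)|}.
\end{equation}
The series converges since $\ent(x) < a$. Its first term is a positive constant.
By Lemma \ref{L1}.1,
\begin{equation}
|\B_n(gx, \epsilon)| \: \ge \: e^{-\delta} \: J_g(x) \: |\B_{n+1}(x, \epsilon)|.
\end{equation}
Therefore
\begin{equation}
J_g(x) \: u(gx) \: \le \: e^{\delta} \sum_{n=0}^\infty
\frac{e^{-an}}{|\B_{n+1}(x, \epsilon)|} \: \le \: e^{a + \delta} \: u(x).
\end{equation}
This is one half of (\ref{tempered}). The other half is the same inequality for
$g^{-1}$ at the point $gx$.
\end{proof}

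\section{The Lyapunov Exponent} \label{S4}

In this section we bound the Lyapunov exponent of the random walk by the local
entropy. The result is an analog of one direction of Pesin's formula
\cite{Mane}. The transition probabilities of our walk depend on the position, and
we give a direct proof. Its main step, Lemma \ref{L2}, is an integrated variant of
the reparametrization arguments of Yomdin \cite{Yomdin} and Burguet \cite{Burguet}.

\begin{lemma} \label{L2}
Let $D_0, \ldots, D_\ell$ be open balls of radius $\rho$ in $\R^q$. For
$1 \le k \le \ell$, let $f_k$ be a $C^2$ map to $\R^q$ with invertible derivative,
defined on the ball of radius $3\rho$ concentric with $D_{k-1}$. Suppose that there
are constants $b_k > 0$ with
\begin{equation} \label{bk}
\|Df_k\| \le 2 b_k, \qquad \rho \: \|D^2 f_k\| \le b_k
\end{equation}
on that ball. Put $F = f_\ell \circ \ldots \circ f_1$. Let $E$ be the set of
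$x \in D_0$ whose successive images lie in $D_1, \ldots, D_\ell$. Then
\begin{equation}
\int_E \|DF(x)\|^2 \: dx \: \le \: 3q \: 2^{q-1} \rho^q \:
\prod_{k=1}^\ell (50 \, b_k).
\end{equation}
\end{lemma}
\begin{proof}
Call a $C^2$ curve $\sigma : I \to \R^q$, defined on a compact interval,
{\em tame} if $\sigma'$ is nowhere zero and
\begin{equation}
|I| \: \sup |\sigma''| \: \le \: \tfrac14 \: \inf |\sigma'|.
\end{equation}
Restrictions and affine reparametrizations of tame curves are tame. Put
$F_j = f_\ell \circ \ldots \circ f_{j+1}$. Let $E_j(\sigma)$ be the set of $t$ for
which $\sigma(t) \in D_j$ and the successive images of $\sigma(t)$ lie in
$D_{j+1}, \ldots, D_\ell$. We claim that if $\sigma$ is tame then
\begin{equation} \label{claim}
\int_{E_j(\sigma)} \frac{|(F_j \circ \sigma)'|^2}{|\sigma'|} \: dt \: \le \:
3 \rho \prod_{k > j} (50 \, b_k).
\end{equation}

The left-hand side is unchanged by affine reparametrization. After restricting
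$\sigma$ to the smallest closed interval which contains $\sigma^{-1}(D_j)$, we can
assume that $I = [0,1]$ and that $\sigma(0), \sigma(1) \in \overline{D_j}$. Put
$s = \inf |\sigma'|$. Then $|\sigma''| \le s/4$ and $|\sigma'| \le 5s/4$, while
$2\rho \ge |\sigma(1) - \sigma(0)| \ge 7s/8$. It follows that $|\sigma'| < 3\rho$.
This proves (\ref{claim}) for $j = \ell$. It also shows that $\sigma$ stays within
$5\rho/2$ of the center of $D_j$.

Now suppose that $j < \ell$ and that (\ref{claim}) holds for $j+1$. Put
$\tau = f_{j+1} \circ \sigma$ and $b = b_{j+1}$. From (\ref{bk}),
\begin{equation}
0 < |\tau'| \le \frac52 \, bs, \qquad
|\tau''| \: \le \: 2b \cdot \frac{s}{4} + \frac{b}{\rho} \cdot 3\rho \cdot
\frac{5s}{4} \: \le \: 5bs.
\end{equation}
Consider the maximal dyadic intervals $I' \subset [0,1]$ with the property that
$20 \, bs \, |I'| \le \inf_{I'} |\tau'|$. They form a finite partition of $[0,1]$,
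and $\tau$ is tame on each of them. The interval $[0,1]$ does not have the
property. So each $I'$ has a dyadic parent, on which
$\inf |\tau'| < 40 \, bs \, |I'|$. The bound on $\tau''$ then gives
$|\tau'| \le 50 \, bs \, |I'|$ on $I'$. Hence on $E_j(\sigma) \cap I'$, which is
contained in $E_{j+1}(\tau|_{I'})$, we have
\begin{equation}
\frac{|(F_j \circ \sigma)'|^2}{|\sigma'|} \: \le \: 50 \, b \, |I'| \:
\frac{|(F_{j+1} \circ \tau)'|^2}{|\tau'|}.
\end{equation}
We apply the inductive hypothesis to $\tau|_{I'}$ and sum over $I'$. As the lengths
$|I'|$ add up to one, we obtain (\ref{claim}).

Finally, apply (\ref{claim}) with $j = 0$ to the line segments parallel to a
coordinate vector $v_i$. By Fubini's theorem,
$\int_E |DF(x) v_i|^2 \: dx \le (2\rho)^{q-1} \cdot 3\rho \prod_k (50 \, b_k)$.
Since $\|DF\|^2 \le \sum_i |DF \, v_i|^2$, the lemma follows.
\end{proof}

Given an invariant set $Y$, put
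\begin{equation}
\Lambda_n \: = \: \int_Y \sum_w P_x(w) \: \log \|A_w(x)\| \: dx,
\end{equation}
the sum being over the words of length $n$. By stationarity,
$\Lambda_{n+m} \le \Lambda_n + \Lambda_m$. Also $|\Lambda_n| = O(n)$. Hence
$\Lambda(Y) = \lim_{n \to \infty} \Lambda_n/n$ exists and is finite.

\begin{proposition} \label{P3}
If $\ent < a$ on $Y$ then $\Lambda(Y) \le a \, |Y|$.
\end{proposition}
\begin{proof}
We can assume that $|Y| > 0$. Fix $m \ge 1$. Take $n = m\ell$ and divide each word
$w$ of length $n$ into consecutive blocks $w_1, \ldots, w_\ell$ of length $m$. Put
\begin{equation}
W(x, w) \: = \: \frac{\|A_w(x)\|^2}{\prod_{k=1}^\ell \|A_{w_k}(x_{(k-1)m})\|}.
\end{equation}
By stationarity,
\begin{equation} \label{logW}
\int_Y \sum_w P_x(w) \: \log W(x, w) \: dx \: = \: 2 \Lambda_n - \ell \Lambda_m.
\end{equation}

Put $\rho = 2\epsilon$. On the compact sets $K_g^{2r}$, the generators have bounded
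first and second derivatives, and $A_g^{-1}$ is bounded. So for all sufficiently
small $\epsilon$, depending on $m$, the following holds. If a word $f$ of length
$m$ is admissible at a point $z$ and $b = \|A_f(z)\|$, then $f$ is defined on the
$3\rho$-ball around $z$, and on that ball
\begin{equation}
b/2 \: \le \: \|Df\| \: \le \: 2b, \qquad \rho \: \|D^2 f\| \: \le \: b.
\end{equation}
Fix such an $\epsilon$. If $w$ is admissible at $z$, let $E(z, w)$ be the set of $x$
at which $w$ is defined and for which $|x_k - z_k| < \rho$, $0 \le k \le n$. We
apply Lemma \ref{L2} to the blocks of $w$ and the balls centered at the points
$z_{km}$. This gives
\begin{equation} \label{oneword}
\int_{E(z, w)} W(x, w) \: dx \: \le \: C_1 \: 100^\ell,
\end{equation}
with $C_1$ independent of $n$, $z$ and $w$.

Let $\theta$ be $\rho$ times the largest Lipschitz constant of the functions $p_g$.
For $x \in T_0 \cap E(z, w)$,
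\begin{equation}
P_x(w) \: \le \: Q_z(w) \: := \: \prod_{k=1}^n (p_{g_k}(z_{k-1}) + \theta).
\end{equation}
Since $\sum_g p_g = 1$, the sum of $Q_z(w)$ over the words of length $n$ which are
admissible at $z$ is at most $(1 + \theta \, \#S)^n$. Let $G_n$ and $Z$ be as in
Lemma \ref{L1}.3. That lemma and (\ref{oneword}) give
\begin{align} \label{annealed}
\int_{G_n} \sum_w P_x(w) \: W(x, w) \: dx \: & \le \:
\sum_{z \in Z} \: \sum_{w \text{ admissible at } z} Q_z(w) \int_{E(z,w)} W(x, w) \: dx \\
& \le \: C_1 \, |T| \: e^{an} \: (1 + \theta \, \#S)^n \: 100^\ell. \notag
\end{align}

Each point of $Y$ lies in $G_n$ for all large $n$, so $|Y - G_n| \to 0$. As
$|\log W| = O(n)$ whenever $P_x(w) > 0$, the set $Y - G_n$ contributes $o(n)$ to
(\ref{logW}). On $Y \cap G_n$ we use Jensen's inequality and (\ref{annealed}).
Dividing by $n$ and letting $\ell \to \infty$, we obtain
\begin{equation}
2 \Lambda(Y) - \frac{\Lambda_m}{m} \: \le \:
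\left( a + \theta \, \#S + \frac{\log 100}{m} \right) |Y|.
\end{equation}
Letting $\epsilon \to 0$ removes the term with $\theta$. We then let
$m \to \infty$.
\end{proof}

\section{Almost Invariant Measures on Flags} \label{S5}

In this section we use Proposition \ref{P3} to construct an almost invariant
family of probability measures on the flag manifold. The argument is a quantitative
form of the entropy method of Kaimanovich and Vershik \cite{KV} and of Ledrappier's
invariance principle \cite{Ledrappier}.

Let $\Fl$ be the manifold of complete flags in $\R^q$ and let $m_0$ be its
$O(q)$-invariant probability measure. Let $\|\cdot\|$ denote the total variation
norm of a measure. We write
$H(\mu \,|\, \mu') = \int \log \frac{d\mu}{d\mu'} \: d\mu$ for the relative entropy
of two probability measures. All of the measures below have positive continuous
densities with respect to $m_0$. We use three facts.

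The first is Pinsker's inequality $\|\mu - \mu'\|^2 \le 2 H(\mu \,|\, \mu')$. The
second is that if $\overline{\mu} = \sum_i t_i \mu_i$ is a convex combination then
\begin{equation} \label{compensation}
\sum_i t_i \: H(\mu_i \,|\, \mu') \: = \:
\sum_i t_i \: H(\mu_i \,|\, \overline{\mu}) \: + \: H(\overline{\mu} \,|\, \mu'),
\end{equation}
which follows directly from the definition. The third is that for
$A \in \GL_q(\R)$,
\begin{equation} \label{density}
H(A^{-1} m_0 \,|\, m_0) \: \le \: \frac{q(q-1)}{2} \:
\log \left( \|A\| \: \|A^{-1}\| \right).
\end{equation}
To see this, let $\xi_0$ be the standard flag. Given $k \in O(q)$, write $Ak = k'b$
with $k' \in O(q)$ and $b$ upper triangular. The density of $A^{-1} m_0$ at $k\xi_0$
is the Jacobian of $A$ there, which is $\prod_{i<j} |b_{jj}/b_{ii}|$. Each
$|b_{ii}|$ lies between $\|A^{-1}\|^{-1}$ and $\|A\|$.

\begin{proposition} \label{P4}
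Let $Y$ be an invariant set on which $\ent < a$. Then there is a Borel family
$\{\mu(x)\}_{x \in Y}$ of probability measures on $\Fl$ such that
\begin{equation}
\int_Y \sum_{g \in S} p_g(x) \: \| A_g(x) \mu(x) - \mu(gx) \| \: dx \: \le \:
5q \: \sqrt{a} \: |Y|.
\end{equation}
\end{proposition}
\begin{proof}
We can assume that $|Y| > 0$. Summing over the words of length $n$, put
\begin{align}
\mu_n(x) \: & = \: \sum_w P_x(w) \: A_w(x)^{-1} m_0, \\
I_n(x) \: & = \: \sum_w P_x(w) \: H(A_w(x)^{-1} m_0 \,|\, \mu_n(x)). \notag
\end{align}
Splitting off the first letter gives
$\mu_{n+1}(x) = \sum_g p_g(x) \, A_g(x)^{-1} \mu_n(gx)$. Put
\begin{equation}
R_n(x) \: = \: \sum_g p_g(x) \: H(A_g(x)^{-1} \mu_n(gx) \,|\, \mu_{n+1}(x)).
\end{equation}
Relative entropy is unchanged when the same diffeomorphism is applied to both
measures. So applying (\ref{compensation}) to the words with a given first letter,
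we find that
\begin{equation}
I_{n+1}(x) \: = \: \sum_g p_g(x) \: I_n(gx) \: + \: R_n(x).
\end{equation}
Since $I_0 = 0$, stationarity gives $\int_Y I_N = \sum_{n < N} \int_Y R_n$.

By (\ref{compensation}), replacing $\mu_N(x)$ by $m_0$ in the definition of $I_N(x)$
does not decrease it. By (\ref{reversible}), the functions $\log \|A_w^{-1}\|$ and
$\log \|A_w\|$ have the same integral. Hence (\ref{density}) gives
$\int_Y I_N \le q(q-1) \Lambda_N$. Taking $N$ large and using Proposition \ref{P3},
we find an $n$ with
\begin{equation} \label{Rn}
\int_Y R_n(x) \: dx \: \le \: q^2 a \: |Y|.
\end{equation}

Put $\mu = \mu_n$ and
$d(x) = \sum_g p_g(x) \, \| A_g(x)^{-1} \mu(gx) - \mu_{n+1}(x) \|$. Pinsker's
inequality gives $d \le \sqrt{2R_n}$. Since $p_e \ge \frac12$, the term $g = e$
shows that $\|\mu(x) - \mu_{n+1}(x)\| \le 2 d(x)$. Thus
\begin{equation}
\sum_g p_g(x) \: \| A_g(x) \mu(x) - \mu(gx) \| \: \le \: 3 d(x) \: \le \:
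3 \sqrt{2 R_n(x)}.
\end{equation}
The proposition follows from (\ref{Rn}) and the Cauchy-Schwarz inequality.
\end{proof}

\section{Secondary Classes} \label{S6}

In this section we prove Theorems \ref{T1} and \ref{T2} and give some
consequences. Lemma \ref{L3} is a version of the leafwise Stokes' theorem of Heitsch
and Hurder \cite{HH}. The idea that an amenable reduction of the derivative cocycle
kills the forms $h_k$, $k \ge 3$, is due to Hurder and Katok \cite{HK}. We use it in
the form of Lemma \ref{L4}.

Fix a Riemannian metric on $M$. Given an invariant set $Y$, let $M_Y$ be the set of
$z \in M$ such that $\pi_i(z) \in Y$ for some $i$ with $z \in \supp(\phi_i)$. Since
$L_g \subset K_g$, the condition then holds for every such $i$.

\begin{lemma} \label{L3}
Let $\psi \in \I^q$ be closed and let $\omega$ be a smooth form on $M$ of
complementary degree. Suppose that for each $i$, on each plaque $\pi_i^{-1}(x)$ with
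$x \in Y$, we have a smooth form $\beta_i$ whose differential is the restriction of
$\omega$. Suppose that $\beta_i$ is Borel in $x$ and bounded on
$M_Y \cap \supp(\phi_i)$. For $g = g_{ji}$, let $d_g$ be a Borel function such that
$|\beta_i - \beta_j| \le d_g \circ \pi_i$ on
$M_Y \cap \supp(\phi_i) \cap \supp(\phi_j)$. Then
\begin{equation}
\left| \int_{M_Y} \omega \wedge \psi \right| \: \le \: C_2 \: \|\psi\|_\infty
\sum_{g \neq e} \int_{Y \cap L_g} d_g(x) \: dx,
\end{equation}
where $C_2$ depends only on the atlas, the partition of unity and the metric.
\end{lemma}
\begin{proof}
On $U_i$ we can write $\psi = \psi_i \wedge \pi_i^*(dx^1 \ldots dx^q)$. As $\psi$ is
closed, the restriction of $\psi_i$ to each plaque is closed. The product of a form
with $\psi$ depends only on the restriction of that form to the plaques. We apply
Stokes' theorem to $\phi_i \, \beta_i \wedge \psi_i$ on each plaque and integrate
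over $Y \cap T_i$. This gives
\begin{equation}
\int_{M_Y} \phi_i \: \omega \wedge \psi \: = \:
- \int_{M_Y} d\phi_i \wedge \beta_i \wedge \psi.
\end{equation}
Summing over $i$ and using $\sum_j \phi_j = 1$ and $\sum_i d\phi_i = 0$, we obtain
\begin{equation}
\int_{M_Y} \omega \wedge \psi \: = \: - \sum_{i \neq j} \int_{M_Y}
\phi_j \: d\phi_i \wedge (\beta_i - \beta_j) \wedge \psi.
\end{equation}
The $(i,j)$-term is supported in $\supp(\phi_i) \cap \supp(\phi_j)$. The lemma follows
from Fubini's theorem.
\end{proof}

Let $\X = \GL_q(\R)/O(q)$ be the space of inner products on $\R^q$, with an invariant
Riemannian metric. As $\X$ is a symmetric space, any $\GL_q(\R)$-invariant form on it
is closed.

\begin{lemma} \label{L4}
Let $\Omega$ be a $\GL_q(\R)$-invariant form on $\X$ of degree at least two. There is a
linear map $\mu \mapsto \beta(\mu)$, from finite signed measures on $\Fl$ to smooth
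forms on $\X$, and a constant $C_3$ such that
\begin{equation}
d\beta(\mu) = \mu(\Fl) \: \Omega, \qquad A^* \beta(A\mu) = \beta(\mu), \qquad
|\beta(\mu)| \le C_3 \: \|\mu\|
\end{equation}
for all $\mu$ and all $A \in \GL_q(\R)$.
\end{lemma}
\begin{proof}
Let $\Delta$ be the group of invertible upper triangular matrices, so that
$\Fl = \GL_q(\R)/\Delta$. Its identity component acts simply transitively on $\X$. Its
Lie algebra is $\mathfrak{a} \oplus \mathfrak{n}$, with $\mathfrak{a}$ diagonal and
$\mathfrak{n}$ strictly upper triangular. We regard $\Omega$ as a closed element of
$\Lambda^*(\mathfrak{a} \oplus \mathfrak{n})^*$.

Choose $v \in \mathfrak{a}$ with strictly decreasing entries. The operator
$\mathcal{L}_v = d \iota_v + \iota_v d$ on
$\Lambda^*(\mathfrak{a} \oplus \mathfrak{n})^*$ is the coadjoint action of $v$. It is
diagonalizable and commutes with $d$. The eigenvalues of $\operatorname{ad}(v)$ on
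$\mathfrak{n}$ are positive, so the kernel of $\mathcal{L}_v$ is
$\Lambda^* \mathfrak{a}^*$. The component of $\Omega$ in this kernel is its restriction
to $\mathfrak{a}$, which is invariant under the permutations of the diagonal entries.
A permutation-invariant alternating form on $\R^q$ of degree at least two is zero.
Hence we can put $\beta_0 = \iota_v \mathcal{L}_v^{-1} \Omega$, inverting
$\mathcal{L}_v$ on the sum of its nonzero eigenspaces. Then $d\beta_0 = \Omega$.

The diagonal matrices with entries $\pm 1$ fix $v$ and $\Omega$. So $\beta_0$ is
invariant under all of $\Delta$. For a flag $\xi = A\Delta$, put
$\beta_\xi = (A^{-1})^* \beta_0$. This is a smooth equivariant family of primitives of
$\Omega$, whose pointwise norm is a constant. We take
$\beta(\mu) = \int_{\Fl} \beta_\xi \: d\mu(\xi)$.
\end{proof}

We now describe $h_k$ along the leaves. Let $\nabla$ be the Bott connection and let
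$g^N$ be the metric on $TM/T\F$. We take $h_k$ to be the Chern-Simons form of $\nabla$
relative to the metric connection $\nabla + \frac12 (g^N)^{-1} \nabla g^N$. Over $U_i$
we trivialize $TM/T\F$ by $d\pi_i$. Then $\nabla$ is trivial along the plaques, and
$g^N$ becomes a smooth map $f_i : U_i \to \X$. For $g = g_{ji}$ we have
\begin{equation} \label{transition}
f_j \: = \: (A_g \circ \pi_i) \cdot f_i \qquad \text{on } U_i \cap U_j.
\end{equation}
On a plaque, the two connections are the pullbacks under $f_i$ of the trivial
connection on $\X \times \R^q$ and of the associated metric connection for the
tautological metric. Both of these are $\GL_q(\R)$-invariant. Hence on each plaque,
\begin{equation}
h_k \: = \: f_i^* \Omega_k
\end{equation}
for a $\GL_q(\R)$-invariant $(2k-1)$-form $\Omega_k$ on $\X$. In particular, on each
plaque $h_1 = \kappa_1 \, ds_i$, where $\kappa_1$ is a constant and
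$s_i = \frac12 \log \det f_i$. From (\ref{transition}),
$s_i - s_j = \log J_g \circ \pi_i$.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $Y$ be an invariant set on which $\ent < a$.

Suppose first that $k = 1$. Take $u$ from Proposition \ref{P2}, with $\delta = a$, and
put $u_N = \min(\log u, N)$. We apply Lemma \ref{L3} with
$\beta_i = \kappa_1 (s_i - u_N \circ \pi_i)$ and
\begin{equation}
d_g(x) \: = \: |\kappa_1| \: \left| \log J_g(x) + u_N(gx) - u_N(x) \right|.
\end{equation}
Since $|u_N(gx) - u_N(x)| \le |\log u(gx) - \log u(x)|$, these functions are bounded
uniformly in $N$. As $N \to \infty$ they converge pointwise to a function which is at
most $2 |\kappa_1| a$. By dominated convergence,
\begin{equation} \label{bound1}
\left| \int_{M_Y} h_1 \wedge \psi \right| \: \le \: C \: \|\psi\|_\infty \: a \: |Y|.
\end{equation}

Now suppose that $k \ge 3$. Take $\mu$ from Proposition \ref{P4} and apply Lemma
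\ref{L4} to $\Omega_k$. On the plaque $\pi_i^{-1}(x)$, put
$\beta_i = f_i^* \beta(\mu(x))$. By (\ref{transition}), on the intersection of this
plaque with $U_j$ we have
\begin{equation}
\beta_i - \beta_j \: = \: f_j^* \: \beta \big( A_g(x) \mu(x) - \mu(gx) \big), \qquad
g = g_{ji}.
\end{equation}
The derivative of $f_j$ is bounded on $\supp(\phi_j)$. So in Lemma \ref{L3} we can take
$d_g(x)$ to be a fixed multiple of $\|A_g(x) \mu(x) - \mu(gx)\|$. As $p_g$ has a
positive lower bound on the compact set $L_g$, Proposition \ref{P4} gives
\begin{equation} \label{bound2}
\left| \int_{M_Y} h_k \wedge \psi \right| \: \le \:
C \: \|\psi\|_\infty \: \sqrt{a} \: |Y|.
\end{equation}
The constants in (\ref{bound1}) and (\ref{bound2}) do not depend on $Y$, $a$ or $\psi$.

Given $\delta > 0$, Proposition \ref{P1} shows that the sets
$Y_n = \{ n\delta \le \ent < (n+1)\delta \}$ are invariant. Finitely many of them
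partition $T_0$, and the corresponding sets $M_{Y_n}$ partition $M$. We apply
(\ref{bound1}) or (\ref{bound2}) to each $Y_n$ with $a = (n+1)\delta$, add the results
and let $\delta \to 0$. This gives the inequalities of the theorem.

Finally, consider a form (\ref{residual}) and a closed form $\alpha$ of complementary
degree, with values in the orientation bundle. Put
\begin{equation}
\psi \: = \: h_{k_2} \cdots h_{k_s} \: c_1^{j_1} \cdots c_q^{j_q} \wedge \alpha.
\end{equation}
Then $\psi \in \I^q$, and $d\psi \in \I^{q+1} = 0$. If $\ent$ vanishes almost
everywhere then $\int_M h_{k_1} \wedge \psi = 0$ for every $\alpha$. By Poincar\'e
duality, the class of (\ref{residual}) is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If the geometric entropy is zero then $\Ent = 0$. By Proposition \ref{P1}, the local
entropy vanishes almost everywhere. Now apply Theorem \ref{T2}.
\end{proof}

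\noindent
{\bf Remark : } Sections \ref{S2}--\ref{S5} use only two derivatives of the holonomy
maps, and Proposition \ref{P2} uses only one. When $q = 1$, Proposition \ref{P2} and
Lemma \ref{L3}, together with the result of \cite{GLW} on resilient leaves, give a
short proof of Duminy's theorem for smooth foliations.

\subsection{Group actions and higher indices}

Let $\Gamma$ act on $B$ as in the introduction. Integrating a residual class over the
fiber of $(E\Gamma \times B)/\Gamma \to B\Gamma$ gives a class in $\HH^*(\Gamma; \R)$.
The Bott-Thurston class arises in this way from $h_1 c_1^q$.

\begin{corollary}
If the action of $\Gamma$ on $B$ has zero entropy then all of these classes vanish.
\end{corollary}
\begin{proof}
By Thom's theorem, $\HH_*(\Gamma; \R)$ is spanned by maps to $B\Gamma$ from closed
oriented manifolds. Such a map gives a flat $B$-bundle, whose total space is closed
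and foliated. For a suitable atlas, the generators of its holonomy pseudogroup are
restrictions of finitely many elements of $\Gamma$, written in charts of $B$. Hence the
foliation has zero entropy and Theorem \ref{T1} applies.
\end{proof}

\begin{corollary}
Let $G$, $P$, $D$ and $\eta$ be as in \cite[Theorem 6]{GL}, so that (\ref{index})
holds. Suppose that $G$ preserves an orientation of its unit space and that
$\nu^* \Phi_\eta$ is a linear combination of residual classes. If
$\langle \ch(\Ind(D)), \eta \rangle \neq 0$ then the local entropy of $\F$ is positive
on a set of positive measure, and $\F$ has positive geometric entropy.
\end{corollary}
\begin{proof}
By (\ref{index}), some residual class is nonzero. Apply Theorems \ref{T1} and \ref{T2}.
\end{proof}

\noindent
{\bf Remark : } Zero entropy does not force a foliation to have the characteristic
classes of a Riemannian one. For a Riemannian foliation, the real Pontryagin ring of
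the normal bundle vanishes in degrees greater than $q$ \cite{Pasternack}. On the other
hand, take $p > 0$ even and let $\Z^p$ act on $\C P^2 \times (\R/\Z)^p$ by
\begin{equation}
n \cdot ([z_0 : z_1 : z_2], y) \: = \:
\left( [e^{-2\pi i \langle n, y \rangle} z_0 : z_1 :
e^{2\pi i \langle n, y \rangle} z_2], \: y \right).
\end{equation}
The Lipschitz constant of $n$ grows at most linearly in $|n|$, so the entropy is zero.
The suspension over the $p$-torus has codimension $q = p + 4$. Its total space is the
projectivization of $L^{-1} \oplus \C \oplus L$, where $L$ is the Poincar\'e line bundle
on the $2p$-torus. Its normal bundle is the sum of the vertical tangent bundle and a
trivial bundle. The sum of the $(p+2)$-nd powers of the Chern roots of the vertical
tangent bundle is a polynomial in its Pontryagin classes. By localization at the three
coordinate points, the integral of this class is
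$(2^{p+2} - 1) \int c_1(L)^p \neq 0$. Thus the Pontryagin ring is nonzero in degree
$2q - 4 > q$.

\end{document}
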